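\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}{Claim}
\renewcommand{\theClaim}{\Alph{Claim}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\pos}{pos}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
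\newcommand{\fS}{\mathfrak S}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{Families of curves over configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC^n(X)$ be the space of $n$-point subsets of a compact Riemann surface $X$. We prove that if $X$ has genus at least $2$ and $n\ge3$, then every holomorphic family of pointed curves over $\cC^n(X)$, of whatever genus, is either isotrivial or a family of coverings of $X$ branched over the configuration. The same holds for a torus and $n\ge4$, provided that the monodromy of the Artin braid group $B_{n-1}$ is not virtually abelian. Both results extend to families of variation at least $3$ over any finite covering of $\cC^n(X)$ whose fundamental group permutes the points transitively.
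\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the ways in which a curve can depend holomorphically on a finite subset of a compact Riemann surface.

\subsection{Configuration spaces and families of curves}
For a Riemann surface $X$, let $\cC^n(X)$ be the space of subsets $Q=\{q_1,\dots,q_n\}\subset X$ with $n$ elements, and let $\cE^n(X)$ be the space of ordered such subsets. Their fundamental groups are the braid group $B_n(X)$ and the pure braid group $P_n(X)$.

For $n>4$ and non-hyperbolic $X$, the holomorphic self-maps of $\cC^n(X)$ were determined by V.~Lin \cite{Lin} ($\C$ and $\mathbb{CP}^1$), V.~Zinde ($\C^*$) and Y.~Feler \cite{Fe} (tori). For a torus, such a map $F$ is either \emph{tame}, that is, $F(Q)=T(Q)Q$ with $T(Q)\in\Aut X$, or has its image in one orbit of $\Aut X$. Thus the pointed curve $(X,F(Q))$ is either isomorphic to $(X,Q)$ or independent of $Q$. The general problem behind these theorems is to find \emph{all} holomorphic rules that assign to $Q$ a pointed curve, of any genus and with any number of marked points.

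\begin{Definition}
A \emph{family of curves} over a connected complex manifold $B$ is a proper holomorphic submersion $\pi\colon\cY\to B$ whose fibres $Y_b$ are connected curves of genus $g$, together with a submanifold $M\subset\cY$ of marked points which is an unbranched covering of $B$ of degree $m\ge0$. We assume $2g-2+m>0$. The \emph{variation} of the family is the dimension of the image of $B$ in the moduli space. A family of variation $0$ is \emph{isotrivial}.

Let $B\to\cC^n(X)$, $b\mapsto Q(b)$, be a connected finite unbranched covering. A family over $B$ is a \emph{Hurwitz family} if there is a holomorphic map $p\colon\cY\to X$, non-constant on the fibres, such that all critical points of $p|_{Y_b}$ and all marked points of $Y_b$ lie over $Q(b)$.
\end{Definition}

A Hurwitz family is obtained from a finite unbranched covering of $\{(x,b)\mid x\notin Q(b)\}$ by filling in the punctures and marking some of them. So Hurwitz families are described by subgroups of finite index in $B_{n+1}(X)$, and their fibres can have arbitrarily large genus. Our first result says that there is no other construction.

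\begin{Theorem}\label{T1}
Let $X$ be a compact Riemann surface of genus at least $2$, and let $n\ge3$. Every family of curves over $\cC^n(X)$ is either isotrivial or a Hurwitz family.
\end{Theorem}

For tori we need an assumption on the monodromy.

\begin{Theorem}\label{T2}
Let $X$ be a torus, let $n\ge4$, and let $B_{n-1}\subset B_n(X)$ be the group of braids in a disc containing $n-1$ of the points. A family of curves over $\cC^n(X)$ is a Hurwitz family whenever the monodromy image of $B_{n-1}$ is not virtually abelian.
\end{Theorem}

Both theorems follow from one that allows the curve to be a multivalued function of the configuration. Call a covering $B\to\cC^n(X)$ \emph{transitive} if the image of $\pi_1(B)$ in the symmetric group $\mathbf S(n)$ is transitive.

\begin{Theorem}\label{T3}
Let $X$ be a compact Riemann surface of genus $h\ge1$, and let $\cY$ be a family of curves of variation at least $3$ over a transitive finite unbranched covering $B$ of $\cC^n(X)$. If $h=1$, assume that
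\begin{itemize}
\item[$(*)$] for some disc containing fewer than $n$ points of the base configuration, the braids of $\pi_1(B)$ supported in this disc have a monodromy image that is not virtually abelian.
\end{itemize}
Then $\cY$ is a Hurwitz family.
\end{Theorem}

I do not know whether $(*)$ can be dropped. The method says nothing about genus $0$ or about $n=2$.

Problems of this kind are surveyed by B.~Farb \cite{Fa}. L.~Chen and N.~Salter \cite{CS} studied holomorphic maps between configuration spaces of two Riemann surfaces. They also proved that for $n\ge26$ and $g\le n-2$ the only non-constant holomorphic map $\cC^n(\C)\to\cM_g$ is the hyperelliptic one. R.~De~Pool, P.~Huxford, D.~Minahan and J.~Schillewaert \cite{DHMS} determined the holomorphic maps $\cC^n(\C)\to\cC^m(\C)$ for $n\ge5$ and all $m$. For $g\ge4$ and $g'\le3\cdot2^{g-3}$, non-constant holomorphic maps $\cM_{g,r}\to\cM_{g',r'}$ are forgetful \cite{AAS,DS}. F.~Benirschke and C.~Serv\'an \cite{BS} showed that holomorphic isometric embeddings of Teichm\"uller spaces of dimension at least $2$ come from branched coverings. These results fix the target curve, bound its genus, or assume that the map is an isometry. We make no such assumption, and we use no classification of homomorphisms.

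\subsection{Plan of the proof of Theorem \ref{T3}}
A vanishing theorem shows that the family persists when the complex structure of $X$ changes (Section \ref{S2}). We may therefore pinch curves on $X$ and look at the stable limits of the fibres. A component of such a limit that moves with the configuration depends on the points of only one component of the degenerate curve $(X,Q)$. It thus has a \emph{position} in the dual graph of the pinched surface.

The main step is a theorem of Lefschetz type (Section \ref{S3}): the moving components carry all of the first cohomology of the universal dual graph. Hence the position defines cohomology classes on $\cY$. Using some facts about Teichm\"uller discs (Section \ref{S4}), we assemble these classes into a copy of $H^1(X)$ in $H^1(\cY)$ (Section \ref{S5}). This gives a map $\cY\to\Jac(X)$. In Section \ref{S6} we show that it comes from the required map $p$, and we deduce Theorems \ref{T1} and \ref{T2}.

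\subsection{Notation and definitions}
Cohomology of groups and spaces has rational coefficients. An orbifold is a smooth Deligne--Mumford stack; compact orbifolds are assumed to have projective coarse spaces.

Put $X^\circ=X$ if $h\ge2$. If $h=1$, choose an origin $o$ and put $X^\circ=X\setminus\{o\}$; until Section \ref{S6} we discard the configurations containing $o$. Let $R$ be the topological surface $X^\circ\setminus Q$, and let $\Mod(R)$ be its mapping class group, with $o$ fixed if $h=1$. The fibre of $\Teich(R)\to\Teich(X^\circ)$ over $X$ is the universal covering of $\cE^n(X^\circ)$, and $B_n(X^\circ)$ is the kernel of $\Mod(R)\to\Mod(X^\circ)$. We write $P=P_n(X^\circ)$, and $\tau_c$ for the Dehn twist about a curve $c$.

Let $S$ be the topological fibre of the family with its marked points removed, and let $\rho$ be the monodromy, with values in $\Mod(S)$. The subgroup $\Mod(S)[3]$ consists of the classes that fix each puncture and act trivially on $H_1(S;\Z/3)$. For a family of stable pointed curves we put $\cL=\omega_\pi(M)$ and $\kappa=\pi_*(c_1(\cL)^2)$.

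We use the following known facts.

\begin{Claim}[\cite{Ar,IS,Mc,AAS,DS}]\label{CA}
Over a connected smooth quasi-projective base, every family of curves is algebraic, and there are finitely many non-isotrivial families of a given type. The equivariant classifying map of a non-isotrivial family is determined by its monodromy. The monodromy group of such a family is infinite, preserves no multicurve, and has finite centralizer.
\end{Claim}

\begin{Claim}[\cite{Iv,dJO}]\label{CB}
The group $\Mod(S)[3]$ is torsion-free. If one of its elements preserves a multicurve, it preserves each of its curves, their sides, and each complementary component $V$; its image in $\Mod(V)$ is trivial or of infinite order. A family with monodromy in $\Mod(S)[3]$ over the complement of a normal crossing divisor extends to a stable family. The monodromy round a branch of the divisor is a product of positive powers of the twists about the curves pinched there.
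\end{Claim}

\begin{Claim}[\cite{Ar,ACG,Ke}]\label{CC}
The class $\kappa$ is ample on $\overline\cM_{g,m}$. For a generically smooth stable family of variation $r$ over a projective variety, $\cL$ is nef of numerical dimension $r+1$. If the base is a curve and $r=1$, the cotangent line along any marked section has positive degree.
\end{Claim}

\begin{Claim}[Kawamata--Viehweg, Koll\'ar; see \cite{EV,Ko}]\label{CD}
Let $Z$ be a variety with rational singularities and $L$ a line bundle on it.

$a)$ If $Z$ is projective and $L$ is nef of numerical dimension $\nu$, then $H^j(Z,L^{-1})=0$ for $j<\nu$. Suppose moreover that $L=f^*L'$, where $f\colon Z\to Z'$ is a surjection with connected fibres, $Z'$ has rational singularities and $L'$ is nef and big. Then $H^\nu(Z',L'^{-1})\cong H^\nu(Z,L^{-1})$.

$b)$ Let $Z$ be Gorenstein and let $f\colon Z\to D$ be a flat projective map to a polydisc, of relative dimension $d$. If $L$ is nef on the fibres and has numerical dimension $\nu$ on a general fibre, then $R^if_*(\omega_Z\otimes L)=0$ for $i>d-\nu$. By base change and duality, $H^j(Z_t,L^{-1})=0$ for $j<\nu$ on every fibre $Z_t$.
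\end{Claim}

The vanishing statements also hold for Deligne--Mumford stacks, since the groups in $a)$ and the sheaves in $b)$ are direct summands of the corresponding ones on a smooth alteration.

\section{Configuration spaces of universal families}\label{S2}

In this section we consider a family of variation at least $2$ over a finite unbranched covering $B$ of $\cC^n(X^\circ)$.

\subsection{A vanishing lemma}

\begin{Lemma}\label{van}
Let $\pi\colon\cY\to Z$ be a generically smooth stable family of variation $r$ over a compact connected orbifold, and let $\cF=R^1\pi_*\cL^{-k}$ with $k\ge1$.

$a)$ $H^j(Z,\cF)=0$ for $j<r$.

$b)$ Let $r=1$, and let $Z'\to Z$ be a map from a compact connected orbifold over which the family is not isotrivial. Then $H^1(Z,\cF)\to H^1(Z',\cF)$ is injective.
\end{Lemma}

\begin{proof}
Pull-back along a surjection of compact orbifolds is injective on the cohomology of vector bundles. So we may assume that $Z$ is a manifold and that the singular fibres lie over a normal crossing divisor. Then $\cY$ has toric, hence rational, singularities. Since $\pi_*\cL^{-k}=0$, we have $H^j(Z,\cF)=H^{j+1}(\cY,\cL^{-k})$, and $a)$ follows from Claims \ref{CC} and \ref{CD}.

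In $b)$ we may also assume that the family is pulled back from a smooth curve $C$ by a map with connected fibres. Claim \ref{CD}, applied to the total spaces, gives $H^1(Z,\cF)=H^1(C,\cF)$. This group injects into $H^1(Z',\cF)$ because $Z'\to C$ is surjective.
\end{proof}

\subsection{Varying the complex structure}
We compactify finite coverings of the moduli space of $R$, and of its fibres $\cE^n(X^\circ)$, as orbifolds over the Deligne--Mumford compactification. The local equations of the boundary are the $N$th roots of the plumbing parameters, for a sufficiently divisible $N$. The boundary is then a normal crossing divisor.

The next statement is an infinitesimal relative of Siu's rigidity theorem; compare \cite{DM}.

\begin{Proposition}\label{ext}
The classifying map of the family extends to a $\rho$-equivariant holomorphic map $F\colon\Teich(R)\to\Teich(S)$, which has the same generic rank on all fibres over $\Teich(X^\circ)$. The group
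\[
\fS=\{(\gamma,\delta)\in\Mod(R)\times\Mod(S)\mid F\gamma=\delta F\}
\]
maps to $\Mod(R)$ with finite kernel and with image of finite index.
\end{Proposition}

\begin{proof}
Choose a subgroup $\Gamma_1\subset P\cap\pi_1(B)$ of finite index, normal in $\Mod(R)$, with $\rho(\Gamma_1)\subset\Mod(S)[3]$. Let $Z_X$ be the corresponding compactified covering of $\cE^n(X^\circ)$. As $X$ varies, these orbifolds form a smooth family with relative normal crossing boundary. Let $U\subset\Teich(X^\circ)$ be the set of points for which $\rho|_{\Gamma_1}$ is the monodromy of a holomorphic family. For $X\in U$ this family is unique, and it gives a map $f_X\colon Z_X\to\overline\cM_{g,m}$. The geodesic homotopy in the Weil--Petersson completion shows that the class $f_X^*\kappa$ depends only on $\rho$. Its numerical dimension is the variation, so the variation is constant on $U$.

The pull-back by $f_X$ of the logarithmic tangent bundle of $\overline\cM_{g,m}$ is $R^1\pi_*\cL^{-1}$. The obstructions to deforming the logarithmic map $f_X$ along with its source lie in $H^1$ of this bundle, and the deformations form a torsor under $H^0$ \cite{Ka}. Both groups vanish by Lemma \ref{van}. So the relative space of such maps is \'etale over the parameter space at $f_X$. Thus $U$ is open, and $f_X$ depends holomorphically on $X$.

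Let $X_k\in U$ converge to a point $X$, and choose points $x_k\to x$ of $\Teich(R)$ over them. The classifying maps $F_k$ do not increase Kobayashi distances. Hence fixed generators of $\rho(\Gamma_1)$ move the points $F_k(x_k)$ a bounded distance. This group preserves no multicurve and has finite centralizer, so these points stay in a compact set \cite[\S3]{Mc}. A subsequence of the $F_k$ converges, and $X\in U$. Therefore $U=\Teich(X^\circ)$, and we obtain $F$. By uniqueness it is equivariant under all of $\pi_1(B)$.

Each map $F\gamma$, $\gamma\in\Mod(R)$, defines a non-isotrivial family over the open part of $Z_X$. By Claim \ref{CA} there are finitely many such maps modulo $\Mod(S)$, so the image of $\fS$ has finite index. The kernel fixes a point of $\Teich(S)$, so it is finite.
\end{proof}

Put $\hG=\fS\cap(\Mod(R)[3]\times\Mod(S)[3])$. We view $\hG$ as a subgroup of finite index in $\Mod(R)$ and write $\rho$ for its projection to $\Mod(S)$. Let $\Gamma=\hG\cap P$, and let
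\[
1\to\pi_1(S)\to\Pi\to\Gamma\to1
\]
be the fundamental group of the corresponding family of punctured curves. The group $\fS$ acts on $H^*(\Pi)$. Let $\fS_0$ be the preimage of $B_n(X^\circ)$ in $\fS$; it contains $\pi_1(B)$. We fix $N$ such that $\tau_c^N\in\hG$ for all $c$.

\subsection{Active components}
For a curve $c\subset R$, let $\varphi(c)$ be the support of the multitwist $\rho(\tau_c^N)$; it may be empty. For a multicurve $\mu$ put $\varphi(\mu)=\bigcup_{c\in\mu}\varphi(c)$. By Claim \ref{CB}, this is the multicurve of $S$ that is pinched when $\mu$ is pinched.

For a component $W$ of $R\setminus\mu$, let $\Gamma_W$ consist of the braids in $\Gamma$ that move the points of $Q$ lying in $W$ inside $W$ and leave the other points fixed.

\begin{Definition}
A component $V$ of $S\setminus\varphi(\mu)$ is \emph{active at} $W$ if $\rho(\Gamma_W)$ has non-trivial image in $\Mod(V)$, the boundary curves of $V$ being treated as punctures. It is \emph{passive} if it is active at no $W$.
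\end{Definition}

\begin{Lemma}\label{act}
Let $V$ be active at $W$.

$a)$ The group $\rho(\Gamma_W)$ preserves no multicurve in $V$. An element of $\hG$ that preserves $\mu$ and commutes with $\Gamma_W$ acts trivially on $V$. In particular, $W$ is unique.

$b)$ If $\mu'\subset\mu$, then the component of $S\setminus\varphi(\mu')$ containing $V$ is active at the component of $R\setminus\mu'$ containing $W$.
\end{Lemma}

\begin{proof}
Pinch $\mu$ and move the points lying in $W$. The component $V$ of the stable fibre forms a family of curves over a quasi-projective base, with monodromy $\rho(\Gamma_W)|_V$. This group is infinite by Claim \ref{CB}, so $a)$ follows from Claims \ref{CA} and \ref{CB}. Part $b)$ is immediate from the definition.
\end{proof}

\section{A cell structure on the set of degenerate fibres}\label{S3}

From now on the variation is at least $3$.

\subsection{The complexes}
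Let $A$ be a non-empty multicurve in $X^\circ$ all of whose components are non-separating. Let $G_A$ be its dual graph, with edges of length $1$. We identify $H^1(G_A)$ with the subspace of $H^1(X)$ spanned by the classes $[a]$ dual to the curves $a\in A$.

A multicurve $\mu\subset R$ \emph{lies over} $A$ if each of its curves is isotopic in $X^\circ$ to a curve of $A$, and every curve of $A$ occurs. Give the curves of $\mu$ positive weights, with sum $1$ over each $a\in A$. The weighted multicurves form a cell complex $K=K_A$, with one cell for each $\mu$; the cells are products of simplices.

The complex $K$ is contractible. Indeed, it is a point for $n=0$. Forgetting $q_n$ is a cellular map whose fibre over a weighted multicurve is the tree dual to that multicurve in the universal covering, as in \cite{KLS}.

For a weighted $\mu$, every component $W$ of $R\setminus\mu$ has a position in $G_A$. If $W$ corresponds to a component of $X^\circ\setminus A$, its position is that vertex. Otherwise $W$ is a punctured annulus parallel to some $a$. Its position is then the point that divides the edge $a$ according to the total weights on the two sides of $W$.

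Let $\cG\to K$ be the complex whose fibre over $\mu$ is the dual graph of $\varphi(\mu)$. Its cells are pairs $(\mu,V)$ and $(\mu,e)$, where $V$ is a component of $S\setminus\varphi(\mu)$ and $e\in\varphi(\mu)$. By Lemma \ref{act}, the cells $(\mu,V)$ with $V$ active form a subcomplex $\cA$. Sending $V$ to the position of the component at which it is active gives a continuous $\Gamma$-invariant map
\[
\pos\colon\cA\to G_A .
\]
Stabilizers in $\Gamma$ fix cells pointwise, and the complex $\cG/\Gamma$ is finite and connected.

Replacing the dual graphs by the dual trees in the universal covering of $S$, we get a contractible complex $\cT$ on which $\Pi$ acts with quotient $\cG/\Gamma$. This gives a ring homomorphism $H^*(\cG/\Gamma)\to H^*(\Pi)$, injective in degree $1$.

\subsection{A Lefschetz theorem}

\begin{Theorem}\label{lef}
$H^j(\cG/\Gamma,\cA/\Gamma)=0$ for $j\le2$.
\end{Theorem}

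\begin{proof}
\emph{Step 1: the central fibre.} Let $D$ be a polydisc of deformations of a stable curve obtained by pinching $A$, with the $N$th roots $t_a$ of the plumbing parameters among its coordinates. The compactified coverings associated with $\Gamma$ form a proper family $Z\to D$, which carries a stable family $\cY\to Z$. Locally $t_a=\prod x_c$, where $x_c$ runs over the equations of the boundary branches whose curves $c$ are isotopic to $a$ in $X^\circ$. So $Z\to D$ is flat, and its central fibre $Z_0$ is locally a product of normal crossing hypersurfaces.

The normalized closed strata $Z_\mu$ of $Z_0$ are compact connected orbifolds. They are indexed by the cells of $K/\Gamma$: the fundamental group of the open part of $Z$ is generated by $\Gamma$ and the twists $\tau_c^N$, $c\in\mu$, and these twists fix $\mu$. The tensor product of the usual resolutions is an exact sequence
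\begin{equation}\label{MV}
0\to\cO_{Z_0}\to\bigoplus_{\dim\mu=0}\cO_{Z_\mu}\to\bigoplus_{\dim\mu=1}\cO_{Z_\mu}\to\cdots .
\end{equation}
Let $\cF=R^1\pi_*\cL^{-2}$, let $\cF_\mu$ be its restriction to $Z_\mu$, and let $\cF_\bullet$ be the complex of these restrictions given by \eqref{MV}. The total space $\cY$ is Gorenstein with toric singularities, and $\cL$ has numerical dimension at least $4$ on its general fibre over $D$. Claim \ref{CD}$(b)$ gives
\begin{equation}\label{hyp}
\mathbb H^j(\cF_\bullet)=H^j(Z_0,\cF)=H^{j+1}(\cY_0,\cL^{-2})=0\qquad(j\le2).
\end{equation}

\emph{Step 2: the passive part.} Each component $V$ of $S\setminus\varphi(\mu)$ gives a generically smooth stable family $\cY_V\to Z_\mu$, with its nodes marked. Denote its bundles by $\cL_V$ and $\cF_V$. The open part of $Z_\mu$ is a finite covering of the product of the configuration spaces of the components $W$, taken modulo $\C^*$ for annuli. So if $V$ is passive, the monodromy of $\cY_V$ is finite, hence trivial, and $\cY_V$ is a product with fibre $Y_V$. Such a $V$ remains a passive component, with the same curve $Y_V$, for every $\mu'\supset\mu$.

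We thus have two coefficient systems on $K/\Gamma$. The space $\cP(\mu)$ has a basis of passive components, and $\cN(\mu)$ has a basis of curves of $\varphi(\mu)$, oriented $\Gamma$-invariantly. The relative cochains fit into an exact sequence of complexes
\begin{equation}\label{rel}
0\to C^{\bullet-1}(\cN)\to C^\bullet(\cG/\Gamma,\cA/\Gamma)\to C^\bullet(\cP)\to0 .
\end{equation}

The dual of $\cF_\mu$ is $\pi_*(\omega_\pi\otimes\cL^2)$. The sections supported on $\cY_V$ form the dual of $\cF_V$. Hence there are exact sequences
\begin{equation}\label{split}
0\to\cF'_\mu\to\cF_\mu\to\cF''_\mu=\bigoplus_{V\ \mathrm{active}}\cF_V\to0,
\end{equation}
compatible with restriction to smaller strata. The dual of $\cF'_\mu$ records the restrictions of a section to the passive components and its residues at all the nodes. So $\cF'_\mu$ is a trivial bundle.

For each passive $V$ and each of its nodes, choose a section of $\omega_\pi\otimes\cL^2$ on $Y_V$ with residue $1$ at this node and $0$ at the others. These choices can be made $\Gamma$-invariantly and compatibly with restriction, since an element of $\Mod(S)[3]$ that induces an automorphism of $Y_V$ induces the identity. They identify the system of fibres of $\cF'_\mu$ with
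\[
\cN(\mu)_\C\oplus\bigoplus_{V\ \mathrm{passive}}H^1(Y_V,\cL_V^{-2}).
\]
Each of the last summands is non-zero, so this system contains $(\cN\oplus\cP)_\C$ as a direct summand.

The group $H^q(Z_\mu,\cO)$ is represented by the conjugates of holomorphic $q$-forms, and these representatives are preserved by restriction. Therefore the cohomology of the complex of constant sections is a direct summand of $\mathbb H^*(\cF'_\bullet)$. We obtain injections
\begin{equation}\label{inj}
H^j(\cN)\oplus H^j(\cP)\hookrightarrow\mathbb H^j(\cF'_\bullet).
\end{equation}

\emph{Step 3: degrees $0$ and $1$.} By Lemma \ref{van}, $H^0(Z_\mu,\cF''_\mu)=0$ for all $\mu$. So $\mathbb H^0(\cF''_\bullet)=0$, and \eqref{hyp} and \eqref{split} give $\mathbb H^j(\cF'_\bullet)=0$ for $j\le1$. By \eqref{rel} and \eqref{inj}, the theorem holds for $j\le1$. In particular, $\cA/\Gamma$ is connected.

\emph{Step 4: degree $2$.} In the same way, it is now enough to prove $\mathbb H^1(\cF''_\bullet)=0$. As the bundles $\cF''_\mu$ have no sections, an element of this group is a collection of classes $s(\mu,V)\in H^1(Z_\mu,\cF_V)$, indexed by the cells of $\cA/\Gamma$ and compatible with restriction.

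Let $(\mu,V)$ be a face of $(\mu',V')$. If $\cY_V$ has variation at least $2$, then $s(\mu,V)=0$ by Lemma \ref{van}$(a)$, and so $s(\mu',V')=0$. If it has variation $1$, then $Z_{\mu'}$ dominates the image of $Z_\mu$ in the moduli space of $V$, because $V'$ is active. Hence $V'=V$, and Lemma \ref{van}$(b)$ applies. In both cases
\[
s(\mu,V)=0\iff s(\mu',V')=0 .
\]
Finally, $c_1(\cL)^3$ is numerically non-trivial on a general fibre of $\cY\to D$, and so on some component of $\cY_0$. This component is a family $\cY_V$ of variation at least $2$. Thus $s$ vanishes on one cell, and by connectedness on all of them.
\end{proof}

\subsection{Position classes}
Theorem \ref{lef} allows us to define
\[
\eta_A\colon H^1(G_A)\xrightarrow{\ \pos^*\ }H^1(\cA/\Gamma)\cong H^1(\cG/\Gamma)\hookrightarrow H^1(\Pi).
\]
For a single oriented curve $a$ we write $\eta_a=\eta_{\{a\}}([a])$.

\begin{Corollary}\label{eta}
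$a)$ If $A'\subset A$, then $\eta_A$ extends $\eta_{A'}$.

$b)$ The cup product of any two classes in the image of $\eta_A$ is zero.

$c)$ The collection of maps $\eta_A$ is $\fS$-equivariant. In particular, their images are fixed by $\fS_0$.
\end{Corollary}

\begin{proof}
Forgetting the curves over $A\setminus A'$ maps the complexes for $A$ to those for $A'$. By Lemma \ref{act}$(b)$ it preserves $\cA$ and commutes with $\pos$; this gives $a)$. The products in $b)$ vanish on $\cA/\Gamma$ because $G_A$ is a graph, and $H^2(\cG/\Gamma)\to H^2(\cA/\Gamma)$ is injective. Part $c)$ holds because the construction involves no choices.
\end{proof}

\begin{Definition}
Let $d\subset R$ be a curve bounding a disc in $X^\circ$ that contains at least two points of $Q$, and let $e$ be a curve in $S$. The pair $(d,e)$ is an \emph{anchor} if the following holds for every $\mu$ that is disjoint from $d$ and lies over a single non-separating curve: $e$ is a non-peripheral curve in a component of $S\setminus\varphi(\mu)$ which is active at the component of $R\setminus\mu$ containing $d$. We denote by $\Pi_{d,e}$ the group of elements of $\Pi$ that preserve $d$ and a fixed lift of $e$ to the universal covering of $S$.
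\end{Definition}

\begin{Lemma}\label{anchor}
If $(d,e)$ is an anchor and $q_i$ lies inside $d$, then $\eta_a=q_i^*[a]$ on $\Pi_{d,e}$ for every non-separating curve $a$.
\end{Lemma}

\begin{proof}
The multicurves disjoint from $d$ form a subcomplex $K^d\subset K_{\{a\}}$. It is contractible, being the complex $K$ of the configuration in which the disc is collapsed to a point. Send each $\mu$ to the vertex of the dual tree that contains the lift of $e$. This is a $\Pi_{d,e}$-equivariant map $K^d\to\cT$. Its image lies over $\cA$, and its composition with $\pos$ is the position of $q_i$.
\end{proof}

\section{Some properties of Teichm\"uller discs}\label{S4}

A holomorphic $1$-form $\omega\ne0$ on a compact pointed curve defines a \emph{Teichm\"uller disc}. Its point $\zeta$, $|\zeta|<1$, is the complex structure in which $\omega+\zeta\bar\omega$ is holomorphic.

\subsection{Two standard lemmas}
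The first lemma goes back to I.~Kra \cite{Kr}. The second is an observation attributed to M.~Kontsevich (see \cite{Wr}).

\begin{Lemma}\label{kra}
Let $G$ be a holomorphic map from the unit disc to a Teichm\"uller space, and let $\omega\ne0$ be a holomorphic form on the compact curve $G(0)$. Suppose that the cohomology class of $\omega+\zeta\bar\omega$ has type $(1,0)$ on $G(\zeta)$ for all $\zeta$. Then $G$ is the Teichm\"uller disc of $\omega$. Any two forms with this property are real multiples of each other.
\end{Lemma}

\begin{proof}
By Royden's theorem, the Beltrami coefficient of the Teichm\"uller map $G(0)\to G(\zeta)$ has norm $k\le|\zeta|$. The holomorphic form in the given class pulls back to $\omega+\zeta\bar\omega+du$. The forms $\partial u$ and $\bar\partial u$ have equal norms and are orthogonal to harmonic forms. Hence
\[
|\zeta|^2\|\omega\|^2+\|\partial u\|^2\le k^2\bigl(\|\omega\|^2+\|\partial u\|^2\bigr),
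\]
which forces $du=0$. So the Beltrami coefficient is $\zeta\bar\omega/\omega$, and this determines $\omega$ up to a real factor.
\end{proof}

\begin{Lemma}\label{lin}
Let $\Lambda$ be a holomorphic function on a domain in $\C^k$ such that
\begin{equation}\label{stretch}
\Lambda(u+\zeta\bar u)=\Lambda(u)+\zeta\overline{\Lambda(u)}
\end{equation}
for small $\zeta$. Then $\Lambda$ is a linear form with real coefficients.
\end{Lemma}

\begin{proof}
Differentiating in $\zeta$ gives $\sum\bar u_j\,\partial_j\Lambda=\bar\Lambda$. Differentiating in $\bar u_j$ then shows that $\partial_j\Lambda$ is real, hence constant.
\end{proof}

We shall apply this in period coordinates $u$ on a space of pairs (pointed curve, holomorphic form). In these coordinates the Teichm\"uller discs are $\zeta\mapsto u+\zeta\bar u$.

\subsection{Equivariant cohomology classes}\label{hodge}
The group $\hG$ acts on $H^1(X)$ through a subgroup of finite index in $\mathrm{Sp}(2h,\Z)$. This representation is absolutely irreducible and has infinite image. In each of $H^1(\Gamma)$ and $H^1(\Pi)$, the classes that extend to a smooth compactification form a subspace $W_1$. It is a polarized variation of Hodge structure as $X$ varies, so it is a semisimple $\hG$-module \cite{De}. The action on the quotient by $W_1$ has finite image.

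It follows that \emph{a $\hG$-equivariant map from $H^1(X)$ to $H^1(\Gamma)$ or $H^1(\Pi)$ takes values in $W_1$ and is a morphism of Hodge structures for every $X$}. Indeed, by the theorem of the fixed part the equivariant maps form a Hodge structure $E$ of weight $0$. Since $H^1(X)\otimes E$ embeds in $W_1$, which has only the types $(1,0)$ and $(0,1)$, the structure $E$ has type $(0,0)$.

\begin{Lemma}\label{base}
Every $\hG$-equivariant linear map $\beta\colon H^1(X)\to H^1(\Gamma)$ has the form $\sum\lambda_iq_i^*$ with constant $\lambda_i$.
\end{Lemma}

\begin{proof}
Let $\omega$ be a holomorphic form on $X$. Fix all points but $q_i$. The corresponding curve in the covering is a punctured branched covering $C$ of $X$. When $X$ and the fixed points run through the Teichm\"uller disc of $\omega$, the curve $C$ runs through that of $q_i^*\omega$. By Lemma \ref{kra}, $\beta(\omega)|_C$ is a real multiple of $q_i^*\omega$. So $\beta(\omega)=\sum\lambda_iq_i^*\omega$, where the $\lambda_i$ are real-valued meromorphic functions, hence constants. By linearity they do not depend on $\omega$.
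\end{proof}

\subsection{Line bundles on the universal curve}
For coverings defined by level structures, the following is due to R.~Hain \cite{Ha}. We need it for all finite coverings. The proof uses the finiteness of Mordell--Weil groups over Teichm\"uller curves \cite{Sh,Mo}.

\begin{Lemma}\label{fr}
Let $h\ge2$. An algebraic line bundle on the universal curve over a connected finite unbranched covering of $\cM_{h,k}$ is $\Q$-linearly equivalent on the fibres to $cK_X+\sum d_jq_j$, with rational constants $c$ and $d_j$.
\end{Lemma}

\begin{proof}
We may assume that the degree is $0$, so that we have a section $s$ of the relative Jacobian. Over Teichm\"uller space it lifts to a holomorphic function $\Lambda(x,\omega)$, linear in the form $\omega$.

Suppose that all relative periods of $\omega$ lie in $\Q+i\Q$. The Teichm\"uller disc of $\omega$ then covers a curve that is a finite unbranched covering of the modular curve. Over this curve, $\omega$ projects $s$ to a section of an elliptic modular surface. By Shioda's theorem \cite{Sh} such a section has finite order, so $\Lambda$ satisfies \eqref{stretch} along the disc. These discs are dense.

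By Lemma \ref{lin}, $\Lambda=\int_\xi\omega$ on the set where $\omega$ has simple zeros away from the $q_j$. Here $\xi$ is a flat real homology class relative to the zeros and the points $q_j$. As $\omega$ varies on a fixed curve, $\Lambda$ is single-valued and the zeros are permuted transitively. Hence $\partial\xi=c\operatorname{div}\omega+\sum d_jq_j$. Moving $q_j$ round a loop that lifts to the covering changes $\Lambda$ by an integral period, so $d_j$, and then $c$, is rational. A multiple of $s-(cK_X+\sum d_jq_j)$ is now a flat section of $H_1(X;\R/\Z)$. It is fixed by a subgroup of finite index in $\mathrm{Sp}(2h,\Z)$, so it has finite order.
\end{proof}

\section{The cohomology of $X$ inside the family}\label{S5}

\begin{Theorem}\label{fix}
Under the assumptions of Theorem \ref{T3}, there is a $\hG$-equivariant linear map $\eta\colon H^1(X)\to H^1(\Pi)$ such that

$a)$ its image is fixed by $\fS_0$;

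$b)$ $\eta=q_i^*$ on $\Pi_{d,e}$ for every anchor $(d,e)$ and every $q_i$ inside $d$;

$c)$ $\eta(\omega)\wedge\eta(\omega')=0$ for all holomorphic forms $\omega,\omega'$ on $X$;

$d)$ its composition with $H^1(\Pi)\to H^1(S)$ is injective.
\end{Theorem}

\subsection{Genus at least two}

\begin{Lemma}\label{glue}
For $h\ge2$, the maps $\eta_A$ are the restrictions of a single linear map $\eta\colon H^1(X)\to H^1(\Pi)$.
\end{Lemma}

\begin{proof}
Every class $x\ne0$ lies in some $H^1(G_A)$. The complex of cycles of $x$ is connected \cite{BBM}. This means that any two minimal multicurves $A$ with $x\in H^1(G_A)$ are joined by a chain of such multicurves in which neighbours are disjoint. By Corollary \ref{eta}$(a)$, $\eta(x)=\eta_A(x)$ does not depend on $A$. The function $\eta$ is linear on every Lagrangian subspace, since such a subspace is spanned by disjoint curves.

Put $\Delta(x,y)=\eta(x+y)-\eta(x)-\eta(y)$, and suppose that $\langle x,y\rangle\ne0$. As $h\ge2$, there are $x',y'$ orthogonal to $x$ and $y$ with $\langle x',y'\rangle=-\langle x,y\rangle$. Then $x+x'$ and $y+y'$ are orthogonal. Expanding $\eta(x+y+x'+y')$ in two ways gives $\Delta(x,y)=-\Delta(x',y')$. The same holds for $-x',-y'$, which changes the sign of the right-hand side. So $\Delta(x,y)=0$.
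\end{proof}

\begin{Lemma}\label{nonzero}
The map $\eta$ is not zero.
\end{Lemma}

\begin{proof}
The compactified moduli space associated with $\hG$ is a finite unbranched orbifold covering of the one associated with $\hG P$. By the \emph{average} of a divisor class we mean its direct image divided by the degree. Let $\bar\kappa$ be the average of $\kappa$.

Forgetting $q_i$ presents the second space as the universal curve over a finite covering of $\overline\cM_{h,n-1}$. By Lemma \ref{fr}, $\bar\kappa$ equals $c_iK_X+\sum_{j\ne i}d_{ij}q_j$ on the smooth fibres. The difference of these two classes is represented by a vertical divisor. Near a fibre all of whose nodes are non-separating, the fibres over points of codimension $1$ are irreducible, so this divisor comes from the base. Now pinch a multicurve lying over some $A$, and let $q_i$ run through its component $W$. The degree of $\bar\kappa$ on the resulting curve is therefore
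\begin{equation}\label{deg}
c_i\,|\chi(\overline W)|+\sum_{q_j\in\overline W,\ j\ne i}d_{ij},
\end{equation}
where $\overline W$ is $W$ with the points of $Q$ filled in. Since $\kappa$ is ample on $\overline\cM_{g,m}$, this number is non-negative. It is positive exactly when the stable fibre varies along some lift of the curve. In particular, $d_{ij}\ge0$.

Suppose that all $d_{ij}$ vanish. Then some $c_i$ is positive, since the family is not isotrivial. Let $A$ be the boundary of a pair of pants with connected complement, so that $G_A$ has two vertices. By \eqref{deg} no component is active at an annulus, whereas both vertices lie in $\pos(\cA)$. This contradicts the connectedness of $\cA/\Gamma$. So $d_{ij}>0$ for some $i,j$.

Now let $A=\{a\}$, so that $G_A=\R/\Z$, and suppose that $\eta_a=0$. Then $\pos$ lifts to a function $t\colon\cA/\Gamma\to\R$, with integer values at the vertices. Let $\widetilde X$ be the normalization of the pinched curve, and let $a_\pm\in\widetilde X$ be the preimages of the node. On each stratum $Z_\mu$ with $\dim\mu=0$, take the sum of the classes $\kappa$ of those $\cY_V$ for which $V$ is active and $t(\mu,V)=k$. The average $\kappa_k$ of these sums is a class on the compactified configuration space of $\widetilde X\setminus\{a_\pm\}$.

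Fix all points but $q_i$ in general position, and let $q_i$ run through $\widetilde X$. As $q_j$ tends to $a_\pm$, this curve degenerates into $C_\pm+E_\pm$. Along $C_\pm$ the point $q_j$ lies alone on an annulus and $q_i$ runs through $\widetilde X$. Along $E_\pm$ both points lie on the annulus. Thus
\[
\kappa_k\cdot(C_++E_+)=\kappa_k\cdot(C_-+E_-).
\]
In the central fibre $C_+$ and $C_-$ are the same curve, and so are $E_+$ and $E_-$; the signs correspond to the two ends of the $1$-cells of $K$.

A component that varies along $C_\pm$ has constant position along the $1$-cell. Hence $\kappa_k\cdot C_+=\kappa_k\cdot C_-$. For a component that varies along $E_\pm$, the function $t$ runs along the $1$-cell through an interval $[l,l+1]$. Let $D_l$ be the average degree on $E_\pm$ of the classes $\kappa$ of all such components with a given $l$. Then the two numbers $\kappa_k\cdot E_\pm$ are $D_k$ and $D_{k-1}$. So $D_k=D_{k-1}$ for all $k$. But only finitely many $D_k$ are non-zero, and $\sum D_k=d_{ij}>0$. This is a contradiction.
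\end{proof}

\begin{proof}[Proof of Theorem \ref{fix} for $h\ge2$]
Take the map of Lemma \ref{glue}. Equivariance, $a)$ and $b)$ follow from Corollary \ref{eta} and Lemma \ref{anchor}. The products $x\wedge y$ with $\langle x,y\rangle=0$ span the kernel of the intersection form on $\bigwedge^2H^1(X)$, whose complexification contains $\bigwedge^2H^{1,0}$. By Corollary \ref{eta}$(b)$, $\eta(\omega)\wedge\eta(\omega')$ is exact. This form is holomorphic on a compactification, so it vanishes.

If $d)$ fails, then by irreducibility $\eta$ takes values in $H^1(\Gamma)$. By Lemma \ref{base}, $a)$ and transitivity, $\eta=\lambda\sum q_i^*$. Now $c)$ forces $\lambda=0$, contrary to Lemma \ref{nonzero}.
\end{proof}

\subsection{Tori}

\begin{proof}[Proof of Theorem \ref{fix} for $h=1$]
Let $W$ be the disc in $(*)$, chosen to miss $o$, and let $d$ be its boundary. Some component $V$ of $S\setminus\varphi(d)$ is active at $W$, for otherwise $\rho(\Gamma_W)$ would consist of multitwists along $\varphi(d)$. Let $e$ be a non-peripheral curve in $V$. If $\mu$ lies outside the disc, then $\varphi(\mu)$ is preserved by $\rho(\Gamma_W)$, so by Lemma \ref{act} it does not cut $V$. Hence $(d,e)$ is an anchor. By the same lemma, every element of $\Gamma$ that is the identity on the disc lifts to $\Pi_{d,e}$. Up to taking powers, such elements drag the disc, or a point outside it, round any loop.

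Let $U\subset H^1(\Pi)$ be spanned by the classes $\eta_a$. By Lemma \ref{anchor} for this anchor, $\eta_a\mapsto[a]$ defines a linear map $r\colon U\to H^1(X)$. It is surjective and $\hG$-equivariant. By Section \ref{hodge}, it remains surjective on $U\cap W_1$ and has an equivariant section $\eta$. Property $a)$ holds on all of $U$. For any anchor, the restriction of $u\in U$ to $\Pi_{d,e}$ is $q_i^*r(u)$, which gives $b)$. Property $c)$ is trivial.

If $d)$ fails, then $\eta=\lambda\sum q_i^*$ as before. Evaluating $b)$ on a motion of a point outside the disc gives $\lambda=0$. This is impossible, since $\eta$ is injective.
\end{proof}

\section{Holomorphic families over configuration spaces}\label{S6}

Until Section \ref{last} we keep the assumptions of Theorem \ref{T3}. It is enough to prove that theorem for one complex structure on $X$. Indeed, a Hurwitz family can be transported to any other complex structure without changing its monodromy, and Claim \ref{CA} applies. Using Proposition \ref{ext}, we therefore assume that $X$ is a general point of $\Teich(X^\circ)$. For $h=1$ we restore the configurations containing $o$; the family extends smoothly over them because the local monodromy is trivial.

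By Theorem \ref{fix}$(a)$, the classes $\eta$ descend to the total space $\cY$ over $B$. By Section \ref{hodge}, for some integer $\ell>0$ there is a morphism
\[
\alpha\colon\cY\to\Jac(X),\qquad\alpha^*=\ell\eta .
\]
It extends over the stable fibres, because the total spaces have rational singularities. By Theorem \ref{fix}$(c),(d)$, it is non-constant on the fibres and its image is a curve. Let $X'$ be the normalization of this curve.

\subsection{Special points}
Call a point of $Y_b$ \emph{special} if it is marked or if the differential of $\alpha|_{Y_b}$ vanishes there.

\begin{Lemma}\label{etale}
The special points form an unbranched covering of $B$.
\end{Lemma}

\begin{proof}
Consider pairs $(x,\omega)$, where $x\in\Teich(R)$ and $\omega\ne0$ is a holomorphic form on the underlying compact curve. By Lemma \ref{kra}, $F$ maps the Teichm\"uller disc of $\omega$ to that of $\eta(\omega)|_{F(x)}$. Outside a proper analytic subset, the integral of $\eta(\omega)$ between any two of its zeros or marked points is locally a holomorphic function of the period coordinates of $(x,\omega)$. This function satisfies \eqref{stretch}, so it is linear. Keeping $X$ and $\omega$ fixed, we find that any two local branches $y,y'$ of the special set satisfy
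\begin{equation}\label{diff}
y^*\eta(\omega)-y'^*\eta(\omega)=\sum\lambda_iq_i^*\omega
\end{equation}
with constant $\lambda_i$. This holds for an open set of $\omega$, hence for all $\omega$.

Suppose that two branches come together at a point $y_0$. Then $\eta(\omega)$ vanishes at $y_0$ on the tangent to the fibre, so its value at $y_0$ is a covector on $B$. Both forms on the left of \eqref{diff} tend to this covector. Since the forms $\omega$ have no common zero, all $\lambda_i$ vanish. Hence $\alpha\circ y=\alpha\circ y'$.

So on each nearby fibre, all special points close to $y_0$ have the same image in $X'$. Near $y_0$ the map to $X'$ is a branched covering of a disc by a disc, and it can be branched only over this common image. That point has a single preimage, so the branches coincide.
\end{proof}

Let us mark all special points. The new family satisfies the assumptions of Theorem \ref{T3}, and it is enough to show that it is a Hurwitz family. By Lemma \ref{kra}, its forms $\eta(\omega)$ are proportional on the fibres to the old ones. So from now on we may assume that \emph{all special points are marked}.

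\subsection{Collisions}

\begin{Lemma}\label{node}
If $d$ bounds a disc in $X^\circ$ and $e\in\varphi(d)$, then $(d,e)$ is an anchor.
\end{Lemma}

\begin{proof}
Let $c\subset R$ be non-separating. Choose $(x,\omega)$ with a single horizontal cylinder, with core $c$ and with all punctures on its boundary. The twist $\tau_c$ acts on the Teichm\"uller disc of $\omega$ as a parabolic element. So $\rho(\tau_c^N)$ is a parabolic affine map of $(F(x),\eta(\omega))$, and $\varphi(c)$ consists of the cores of its cylinders \cite{Ve}. Thus every curve of $\varphi(c)$ has a non-zero $\eta$-period.

The curve $e$ has zero periods, because $\alpha$ extends over the fibre on which $e$ is pinched. So for $\mu$ as in the definition of an anchor, $e$ is disjoint from $\varphi(\mu)$ and does not belong to it. The component containing $e$ is active at the component containing $d$, since $\rho(\tau_d^N)$ twists about $e$.
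\end{proof}

We pass to a finite Galois covering of $B$ over which the points $q_i$ are ordered and the monodromy lies in $\Mod(S)[3]$. The marked points become sections. There is at least one of them, for otherwise the fibres would be unbranched coverings of $X'$ and the family would be isotrivial. By Lemma \ref{base}, each marked section $y$ satisfies
\[
y^*\eta=\sum\lambda_iq_i^*
\]
for some vector $\lambda(y)\in\Q^n$. Let $\varepsilon_1,\dots,\varepsilon_n$ be the standard basis of $\Q^n$.

For $h\ge2$, a \emph{test curve} is obtained by moving one point and fixing the others in general position. For $h=1$ it is a curve $t\mapsto(q_1+v_1t,\dots,q_n+v_nt)$, $t\in X$, with $v\in\Z^n$ and $q$ general. In both cases we take a component of its preimage in the covering and compactify it. At each added point exactly one pair $q_i,q_j$ collides.

\begin{Lemma}\label{coll}
Let $y$ be a marked section, and let $C$ be a test curve over which the family is not isotrivial. If $h\ge2$, assume that $\alpha\circ y$ is constant on $C$. Then $\lambda(y)$ lies on the line through $\varepsilon_i$ and $\varepsilon_j$ for some pair $q_i,q_j$ that collides on $C$.
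\end{Lemma}

\begin{proof}
For $h=1$ we use $\alpha-\alpha\circ y$ in place of $\alpha$ in this paragraph, so that $y$ maps to a fixed point of $X'$ in both cases. Let $k$ be the local degree at $y$ of the map from a general fibre to $X'$. Its leading Taylor coefficient is a section over $C$ of the $k$th power of the cotangent line along $y$. By Claim \ref{CC} it vanishes at some point. The other critical points are marked, so they cannot tend to $y$, and the local degree cannot jump. Therefore, at this point $y$ lies on a component of a singular fibre that is contracted by $\alpha$.

The point lies on a boundary divisor over $q_i=q_j$, with corresponding curve $d$. The contracted component persists along this divisor, and it contains a node $e\in\varphi(d)$. So along the divisor $\alpha$ takes the same value at $y$ and at the node. A loop traced by the node can be pushed into the nearby smooth fibres along the annulus of $e$, and a power of it then gives an element of $\Pi_{d,e}$. By Lemma \ref{node} and Theorem \ref{fix}$(b)$, we have $\sum\lambda_kq_k^*=q_i^*$ on the divisor. This means that $\lambda_k=0$ for $k\ne i,j$ and $\lambda_i+\lambda_j=1$.
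\end{proof}

\subsection{Proof of Theorem \ref{T3}}
\emph{The case $h\ge2$.} Let $y$ be a marked section. By Theorem \ref{fix}$(c)$, at most one coordinate of $\lambda(y)$ is non-zero. Choose $j$ with $\lambda_j=0$. By transitivity the family varies with $q_j$. Lemma \ref{coll}, applied to the test curve on which $q_j$ moves, gives $\lambda(y)=\varepsilon_i$ for some $i=i(y)$. Thus
\[
\alpha\circ y=\ell\,\iota(q_i)+c_y ,
\]
where $\iota\colon X\to\Jac(X)$ is an Abel--Jacobi embedding and $c_y$ is a constant.

It follows that $\ell\iota+c_y$ lifts to a non-constant map $X\to X'$. The curve $X'$ generates $\Jac(X)$, so its genus is at least $h$, and this map is an isomorphism. The isomorphisms given by different sections act in the same way on $H^1$, so they coincide. Identifying $X'$ with $X$, we get a map $p\colon\cY\to X$ with $p^*=\eta$ and $p\circ y=q_{i(y)}$ for all $y$.

\emph{The case $h=1$.} Lemma \ref{coll} puts $\lambda(y)$ on the line through some $\varepsilon_i,\varepsilon_j$. As the variation exceeds $1$, the family varies along some test curve with $v_i=v_j$. This puts $\lambda(y)$ on a second such line. Hence $\lambda(y)=\varepsilon_{i(y)}$ for some index $i(y)$.

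Pull back the covering $\ell\colon X\to X$ by $\alpha$. After a further finite covering of the base, a component of the pull-back is a family $\cY_1$ with connected fibres and with a map $p\colon\cY_1\to X$ such that $\ell p=\alpha$. Mark the preimages of the marked points. We may assume that they are sections, and they satisfy $p\circ y=q_{i(y)}+c_y$ with constants $c_y$.

Consider the stable model of $\cY_1$ over a test curve along which it varies. The form $p^*dz$ is a section of $\cL$. Its divisor consists of the marked sections and the components of fibres contracted by $p$. This divisor is nef and big, hence connected. If two sections meet the same connected contracted curve, then $p$ agrees on them along a whole divisor over some $q_i=q_j$, and so their constants are equal. Thus all $c_y$ are equal, and after a translation they are zero.

A deck transformation of $\cY_1\to\cY$ permutes the marked sections and changes $p$ by a translation. Since all $c_y$ vanish, this translation is zero. Hence $\cY_1=\cY$, and again $p^*=\eta$ and $p\circ y=q_{i(y)}$.

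\emph{Descent.} In both cases $p$ is determined by these two properties, and $\eta$ is invariant under $\pi_1(B)$. So $p$ descends to the family over $B$. Its critical points on the fibres are marked, and the marked points lie over $Q$. Thus $\cY$ is a Hurwitz family. \qed

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}\label{last}
Both theorems follow from Theorem \ref{T3} and the next lemma.

\begin{Lemma}
Let $n\ge3$. A non-isotrivial family of curves over $\cC^n(X)$ has variation $n$ if $h\ge2$, and variation $n-1$ if $h=1$.
\end{Lemma}

\begin{proof}
Suppose first that the variation is $1$. On a finite Galois covering, the classifying map factors equivariantly through a hyperbolic algebraic curve. This gives a homomorphism from $B_n(X)$ onto a lattice in $\mathrm{PSL}_2(\R)$. We show that no such homomorphism exists, using the same letters for elements and for their images.

The group $B_n(X)$ is generated by the Artin generators $\sigma_1,\dots,\sigma_{n-1}$ and a subgroup $\Phi$ that commutes with $\sigma_2,\dots,\sigma_{n-1}$. Moreover, $\sigma_1\cdots\sigma_{n-1}^2\cdots\sigma_1\in[\Phi,\Phi]$, and $\sigma_1^2$ lies in the normal closure of $\Phi$ \cite{Be}. Centralizers of non-trivial elements of $\mathrm{PSL}_2(\R)$ are abelian.

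If $\sigma_1^2=1$, the image is a quotient of $\pi_1(X)^n\rtimes\mathbf S(n)$. The commuting conjugate factors then have abelian images, so the image is virtually abelian. Hence $\sigma_1^2\ne1$. If $\sigma_1$ and $\sigma_2$ commute, then all $\sigma_i$ are equal and central, and the image is abelian. So they do not commute. For $n\ge4$ this forces $\Phi=1$, because $\Phi$ commutes with $\sigma_2$ and $\sigma_3$; then $\sigma_1^2=1$. For $n=3$ the group $\Phi$ is abelian, so $\sigma_1^2=\sigma_2^{-2}$ commutes with $\sigma_1$ and $\sigma_2$; again $\sigma_1^2=1$. This is a contradiction.

So the variation is at least $2$, and Proposition \ref{ext} extends the family to a finite covering of $\cM_{h,n}$. For $h=1$ we take $q_n$ as the origin here; the family is isotrivial along the orbits of translations. We may assume that $X$ is very general. Let $\bar\kappa$ be the average of $\kappa$ on $\overline\cM_{h,n}$. It is nef. On the fibre over $X$, the class $\kappa$ descends to a symmetric class. As monodromy acts trivially on the N\'eron--Severi group of this fibre, that class is numerically equal to $\bar\kappa$. It remains to show that it is big.

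Modulo classes that vanish on the fibres over irreducible curves,
\[
\bar\kappa=c\sum_i\omega_i+\sum_{|I|\ge2}b_{|I|}\,\delta_I
\]
(see \cite{ACG}). Here $\omega_i$ is the pull-back by $q_i$ of the relative dualizing sheaf, and $\delta_I$ is the divisor on which the points $q_i$, $i\in I$, have collided. For $h=1$ the first sum is absent. Put $b_1=0$. Over a nodal curve, take a rational component in the cycle that carries $k$ collided points and one moving point. The degree of $\bar\kappa$ on this family is $b_{k+1}-b_k$. So $0\le b_2\le\dots\le b_n$.

Let $h\ge2$. Moving all $n$ collided points along $X$ gives $(2h-2)(nc-b_n)\ge0$. Since $\bar\kappa$ is non-zero on the fibre, $c>0$. Thus $\bar\kappa$ is the sum of a big class and an effective one.

Let $h=1$. Moving one point gives $(n-1)b_2>0$. So $\bar\kappa$ dominates a positive multiple of the pull-back of the sum of the diagonals, which is ample on $X^n/X$.
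\end{proof}

\end{document}
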